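\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\M}{\mathbf M}

\begin{document}

\title[Simple multiplicities and the $abc$ conjecture]
{Multiplicities of simple closed geodesics on once-punctured tori and the $abc$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $abc$ conjecture implies that the simple length spectrum of every hyperbolic once-punctured torus has bounded multiplicity. On each torus, only finitely many lengths then have multiplicity above an absolute constant. In particular, $abc$ over $\Q$ implies that all but finitely many Markoff numbers are the largest entry of at most $768$ Markoff triples. We also prove, with no hypothesis, that a Markoff number with $n\ge1$ distinct odd prime factors is the largest entry of fewer than $4n^2$ triples.
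\end{abstract}

\maketitle

\section{Introduction}

For a complete hyperbolic surface $X$ of finite area, let $m_X(L)$ be the number of unoriented simple closed geodesics of length $L$. This paper is about three questions.\\

Is $m_X(L)$ bounded as $L$ varies?\\

Once $L$ is large, is there a bound that does not depend on $X$?\\

Does a Markoff number belong to a bounded number of triples as the largest entry?\\

McShane and Parlier \cite{MP} proved that all multiplicities equal $1$ outside a meagre subset of Teichm\"uller space, and that every non-constant path meets this subset. They ended their paper with the first question. We answer all three positively for once-punctured tori, assuming the $abc$ conjecture (Conjecture \ref{conj:abc} below).

\begin{theorem}\label{thm:main}
Assume the $abc$ conjecture for number fields. Then every hyperbolic once-punctured torus $X$ has bounded simple length multiplicity. Moreover, $m_X(L)\le 4608$ for all but finitely many $L$. The same statements hold for every hyperbolic four-punctured sphere.
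\end{theorem}

A \emph{Markoff triple} is a solution in positive integers $a\le b\le c$ of
\[
a^2+b^2+c^2=3abc,
\]
and $c$ is then a \emph{Markoff number}. Write $\mu(c)$ for the number of Markoff triples with largest entry $c$.

\begin{theorem}\label{thm:markoff}
Assume the $abc$ conjecture for $\Q$. Then $\mu(c)\le 768$ for all but finitely many $c$. In particular $\mu$ is bounded.
\end{theorem}

These theorems should be compared with the following conjectures.

\begin{conjecture}[Frobenius \cite{Fr}]\label{conj:markoff}
Every Markoff number has $\mu(c)=1$.
\end{conjecture}

\begin{conjecture}[Rivin, Schmutz Schaller; see \cite{Sc}]\label{conj:rivin}
The numbers $m_X(L)$ are bounded in terms of the topology of $X$. For once-punctured tori the bound is $6$.
\end{conjecture}

By Cohn's correspondence \cite{Co}, Conjecture \ref{conj:markoff} says that $m_\M(L)\le6$ on the modular torus $\M$. It is known when $c$ is a prime power and in related cases; see \cite{Ba,Bu} and the book \cite{Ai}. The best general bound we know of is due to Doan, Li and Nguyen \cite{DLN}. They prove $m_X(L)=O((\log L)^2)$ on any once-punctured torus, which gives $\mu(c)=O((\log\log c)^2)$. Gaster, Mart\'inez-Granado and Simon \cite{GMS} obtain large multiplicities on congruence surfaces of growing area. They point out that boundedness is unknown even for $\M$. We know of no earlier derivation of boundedness from the $abc$ conjecture.

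To state that conjecture, let $F$ be a number field and let $h$ be the absolute logarithmic height. For $t\in F\setminus\{0,1\}$ put
\[
\rad(t)=\frac1{[F:\Q]}\sum_{\mathfrak p}\log N\mathfrak p ,
\]
where $\mathfrak p$ runs over the primes of $F$ at which $t$ and $1-t$ are not both units.

\begin{conjecture}[$abc$ for $F$; see \cite{El,BG}]\label{conj:abc}
For every $\kappa>1$, the function $h(t)-\kappa\rad(t)$ is bounded above on $F\setminus\{0,1\}$.
\end{conjecture}

We regard this conjecture as open. Theorems \ref{thm:main} and \ref{thm:markoff} are therefore conditional, and they fall short of Conjectures \ref{conj:markoff} and \ref{conj:rivin}. What we prove without hypothesis is that large multiplicities force the $abc$ inequality to fail by a definite margin. The \emph{trace} of a closed geodesic of length $L$ is $2\cosh(L/2)$.

\begin{theorem}\label{thm:uncond}
For every $\kappa\in[1,\frac43)$ there is an integer $k(\kappa)$ with the following property. Let $X$ be a once-punctured torus whose simple closed geodesics have traces in a number field $F$. Suppose that for infinitely many $L$ there are $k(\kappa)$ simple closed geodesics of length $L$, no two related by an isometry of $X$. Then $h(t)-\kappa\rad(t)$ is unbounded above on $F\setminus\{0,1\}$.

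For $\kappa$ close enough to $1$, one can take $k(\kappa)=769$.
\end{theorem}

So the $abc$ inequality with any one exponent less than $4/3$ already gives bounded multiplicity.

The mechanism is easiest to see for Markoff numbers. Triples $(a_i,b_i,c)$ with a common largest entry are integer points on the conic
\[
a^2-3cab+b^2=-c^2 .
\]
If $p^e$ exactly divides $c$ and $p$ is odd, then $b_i/a_i$ takes one of two values modulo $p^{2e}$. Each triple thus receives a sign at each such prime. The determinant $\Delta_{ij}=a_ib_j-a_jb_i$ is divisible by the \emph{square} of the part of $c$ on which the signs of $i$ and $j$ agree. On average over many triples, that square is almost as large as $c$.

On the other hand $\Delta_{ij}$ is hardly larger than $c$ if $a_i$ and $a_j$ have comparable size. The two estimates are compatible, but they determine $\Delta_{ij}$ up to a small factor. After removing common factors, the Pl\"ucker relation among four suitably chosen triples becomes
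\[
Ax^4+By^4+Cz^4=0 .
\]
Here $x,y,z$ divide $c$, the product $xyz$ is at least about $c^{3/8}$, and $A,B,C$ are at most small powers of $c$. The $abc$ conjecture forbids this.

The signs also give an unconditional bound. Counting square roots of $-1$ modulo $c$ gives the classical estimate $\mu(c)\le 2^{n-1}$, where $n$ is the number of distinct odd primes dividing $c$ (see \cite{Ai}). We replace it by a polynomial one.

\begin{theorem}\label{thm:omega}
If $c$ has $n\geq1$ distinct odd prime factors, then $\mu(c)<4n^2$.
\end{theorem}

Several ingredients have a history. The splitting of $c$ by two triples is familiar from work on Conjecture \ref{conj:markoff}; see \cite{Ba,Bu,Sr}. Averaging divisibility over all pairs is the method of Lenstra \cite{Le} and of Cilleruelo and C\'ordoba \cite{CC}. Our conic lies exactly at the threshold where that method stops giving a bound. Chan \cite{Ch} exploited a perfect square at the corresponding threshold for divisors. The use of $abc$ to bound a configuration of points that cluster at bad primes goes back to Hindry and Silverman \cite{HS} for elliptic curves and to Looper \cite{Lo} for polynomial dynamics. The appendix builds on Bowditch's analysis of the Farey tree \cite{Bo}.\\

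\noindent{\bf Organization.}\\

Section \ref{sec:prelim} recalls what is needed about traces and heights. It also states a growth estimate for traces, whose proof is independent of the rest and is given in the appendix. Section \ref{sec:signs} defines the signs and estimates the determinants. Section \ref{sec:four} applies the $abc$ inequality to four geodesics. In Section \ref{sec:bounded} we average the result and obtain Theorems \ref{thm:uncond} and \ref{thm:main}. Section \ref{sec:markoff} treats Markoff numbers, and the last section lists some problems.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be a once-punctured torus, and identify $H_1(X,\Z)$ with $\Z^2$. Simple closed geodesics correspond bijectively to primitive vectors up to sign. Let $\phi(w)>2$ be the trace of the geodesic $w$. For every basis $u,v$ of $\Z^2$,
\begin{equation}\label{eq:fricke}
\begin{gathered}
\phi(u)^2+\phi(v)^2+\phi(u+v)^2=\phi(u)\phi(v)\phi(u+v),\\
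\phi(u+v)+\phi(u-v)=\phi(u)\phi(v).
\end{gathered}
\end{equation}
We call $(\phi(u),\phi(v),\phi(u+v))$ the triple of the basis. The following facts are classical; see \cite{Bo,Go,MP}.

The triple $(x_0,y_0,z_0)$ of the standard basis identifies Teichm\"uller space with the set of solutions of $x^2+y^2+z^2=xyz$ in $(2,\infty)^3$. Any other triple is obtained from it by permutations and moves $(x,y,z)\mapsto(x,y,xy-z)$. Hence each $\phi(w)$ is an integer polynomial in $x_0,y_0,z_0$.

If two bases have the same triple, some isometry of $X$ takes the three geodesics of the first to those of the second, in order. The isometry group has order at most $12$, and it contains the elliptic involution, which preserves every simple closed geodesic. So each orbit of simple closed geodesics has at most $6$ elements.

For $w=(p,q)$ put $\|w\|=|p|+|q|$. Length extends to a norm on $\R^2$ \cite{MR}, so $\|w\|$ is comparable to the length of the geodesic $w$. If $w$ is primitive and $pq\neq0$, there is a unique unordered basis $\{u,v\}$ in the closed quadrant of $w$ with $u+v=w$. We call $u$ and $v$ the \emph{parents} of $w$. Note that $\|u\|+\|v\|=\|w\|$.

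We need to control the traces of the parents at all places of a number field, including places where the representation is not discrete. Write $\log^+x=\log\max(1,x)$.

\begin{proposition}\label{prop:growth}
Let $|\cdot|$ be any absolute value on a field containing the traces of $X$. There is a constant $C$ such that, for every $w$ with parents $u,v$ and with $n=\|w\|$:
\begin{enumerate}
\item for $y\in\{u,v\}$,
\[
\log^+|\phi(y)|\le \frac{\|y\|}{n}\log^+|\phi(w)|+C\sqrt n\log n ;
\]
\item $\max(|\phi(u)|,|\phi(v)|,|\phi(w)|)\ge 1/(Cn)$.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{app}.

Finally, let $F$ be a number field. For a place $\nu$ of $F$, let $|\cdot|_\nu$ be the absolute value extending the standard one on $\Q$, and put $n_\nu=[F_\nu:\Q_\nu]/[F:\Q]$. For $t\in F^*$,
\[
\sum_\nu n_\nu\log|t|_\nu=0,\qquad h(t)=\sum_\nu n_\nu\log^+|t|_\nu=h(1/t).
\]
If $\nu$ corresponds to the prime $\mathfrak p$, put $\rho_\nu=\log N\mathfrak p/[F:\Q]$. Then $-n_\nu\log|t|_\nu=\rho_\nu\operatorname{ord}_{\mathfrak p}(t)$.

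\section{Equal lengths and signs}\label{sec:signs}

In this section and the next, $X$ is a once-punctured torus with traces in a number field $F\subset\R$, and $k\ge4$ is fixed. We suppose that $L$ tends to infinity along a sequence, and that for each $L$ we are given simple closed geodesics $w_1,\dots,w_k$ of length $L$, no two related by an isometry. Implied constants may depend on $X$, $F$ and $k$, and $L$ is always taken large.

Let $c$ be the common trace and put $H=h(c)$. The given real place shows that $H\ge L/(2[F:\Q])$. Hence $H\to\infty$ and $\|w_i\|=O(H)$.

Let $u_i,v_i$ be the parents of $w_i$, with $\|u_i\|\le\|v_i\|$, and put
\[
a_i=\phi(u_i),\qquad b_i=\phi(v_i),\qquad \alpha_i=\frac{\|u_i\|}{\|w_i\|}\in\Bigl[0,\frac12\Bigr],\qquad \Delta_{ij}=a_ib_j-a_jb_i .
\]
By \eqref{eq:fricke}, all the points $(a_i,b_i)$ lie on the conic
\begin{equation}\label{eq:conic}
a^2-cab+b^2=-c^2 .
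\end{equation}

For $i\neq j$ we have $\Delta_{ij}\ne0$. Otherwise $(a_j,b_j)$ is a positive multiple of $(a_i,b_i)$, and \eqref{eq:conic} forces the two points to be equal. An isometry would then take $w_i$ to $w_j$.

Let $S$ be the finite set of places which are archimedean, or lie above $2$, or at which $x_0,y_0,z_0$ are not all units. All traces are integral outside $S$. Put $E=\sqrt H\log H$. For $\nu\in S$, Proposition \ref{prop:growth} gives
\begin{equation}\label{eq:upper}
\begin{aligned}
\log^+|a_i|_\nu&\le\alpha_i\log^+|c|_\nu+O(E),\\
\log^+|b_i|_\nu&\le(1-\alpha_i)\log^+|c|_\nu+O(E),
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:lower}
\log\max(|a_i|_\nu,|b_i|_\nu,|c|_\nu)\ge -O(\log H).
\end{equation}

Let $Z$ be the set of places at which $c$ is small, in the following sense:
\[
Z=\{\nu\notin S:|c|_\nu<1\}\cup\{\nu\in S:\log|c|_\nu<-H^{3/4}\}.
\]
For $\nu\in Z$ put $z_\nu=-n_\nu\log|c|_\nu>0$. For a function $\psi$ on $Z$ put
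\[
\langle\psi\rangle=\frac1H\sum_{\nu\in Z}z_\nu\psi(\nu).
\]
Since $h(1/c)=H$, we have $\langle1\rangle=1+o(1)$.

Let $\lambda$ be a root of $T^2-cT+1$, and extend each $|\cdot|_\nu$ to $F(\lambda)$ in some way. Put $\xi_i=b_i-\lambda a_i$ and $\xi_i'=b_i-\lambda^{-1}a_i$. Then
\begin{equation}\label{eq:xi}
\xi_i\xi_i'=-c^2,\qquad
\xi_i\xi_j'-\xi_j\xi_i'=(\lambda^{-1}-\lambda)\Delta_{ij},\qquad
(\lambda-\lambda^{-1})^2=c^2-4 .
\end{equation}
For $\nu\in Z$, the \emph{sign} of $w_i$ at $\nu$ is $s_i(\nu)=1$ if $|\xi_i|_\nu\ge|\xi_i'|_\nu$, and $s_i(\nu)=-1$ otherwise.

\begin{lemma}\label{lem:local}
Let $\nu\in Z$ and $i\ne j$. There is $\varepsilon_\nu\ge0$, equal to $0$ if $\nu\notin S$ and $O(E)$ if $\nu\in S$, such that:
\begin{enumerate}
\item if $s_i(\nu)=s_j(\nu)$, then $\log|\Delta_{ij}|_\nu\le2\log|c|_\nu+\varepsilon_\nu$;
\item if $s_i(\nu)\ne s_j(\nu)$, then $\bigl|\log|\Delta_{ij}|_\nu\bigr|\le\varepsilon_\nu$.
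\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\nu\notin S$. The moves do not change the ideal generated by a triple in the valuation ring, so one of $a_i,b_i,c$ is a unit. As $c$ is not a unit, \eqref{eq:conic} shows that both $a_i$ and $b_i$ are units. The numbers $\lambda$ and $\lambda-\lambda^{-1}$ are also units.

Thus $\xi_i$ and $\xi_i'$ are integral, and their difference is a unit. The larger of the two has absolute value $1$, and the smaller has absolute value $|c|_\nu^2$. If the signs agree, both products $\xi_i\xi_j'$ and $\xi_j\xi_i'$ have absolute value $|c|_\nu^2$. If the signs differ, one product has absolute value $1$ and the other $|c|_\nu^4$. Both claims now follow from \eqref{eq:xi}.

Now let $\nu\in S$. Since $|c|_\nu<\exp(-H^{3/4})$, the numbers $|\lambda|_\nu$ and $|\lambda-\lambda^{-1}|_\nu$ are bounded above and bounded away from zero. So $\max(|\xi_i|_\nu,|\xi_i'|_\nu)$ is comparable to $\max(|a_i|_\nu,|b_i|_\nu)$. By \eqref{eq:upper} and \eqref{eq:lower}, the logarithm of the latter has absolute value $O(E)$.

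Hence the larger of $|\xi_i|_\nu,|\xi_i'|_\nu$ is $e^{O(E)}$, and the smaller is $|c|_\nu^2e^{O(E)}$. If the signs agree, both products have absolute value $|c|_\nu^2e^{O(E)}$. If they differ, the absolute values are $e^{O(E)}$ and $|c|_\nu^4e^{O(E)}$. The second is negligible compared with the first, because $E=o(H^{3/4})$. We conclude as before.
\end{proof}

For $\nu\notin S$, we measure the divisibility of $\Delta_{ij}$ that the signs do not explain:
\[
e_{ij}(\nu)=
\begin{cases}
-n_\nu\log|\Delta_{ij}|_\nu-2z_\nu&\text{if $\nu\in Z$ and $s_i(\nu)=s_j(\nu)$,}\\
-n_\nu\log|\Delta_{ij}|_\nu&\text{otherwise.}
\end{cases}
\]
By Lemma \ref{lem:local} and integrality, $e_{ij}(\nu)$ is a non-negative integer multiple of $\rho_\nu$.

\begin{lemma}\label{lem:excess}
For $i\ne j$,
\[
\sum_{\nu\notin S}e_{ij}(\nu)\le\bigl(|\alpha_i-\alpha_j|-\langle s_is_j\rangle\bigr)H+o(H).
\]
\end{lemma}

\begin{proof}
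Put $d=|\alpha_i-\alpha_j|$, and let $Z'\subset Z$ be the set where $s_i=s_j$. For $\nu\in S\setminus Z'$, the triangle inequality and \eqref{eq:upper} give
\[
n_\nu\log|\Delta_{ij}|_\nu\le(1+d)\,n_\nu\log^+|c|_\nu+O(E).
\]
For $\nu\in S\cap Z'$, Lemma \ref{lem:local} gives $n_\nu\log|\Delta_{ij}|_\nu\le-2z_\nu+O(E)$.

Since $c$ is integral outside $S$, we have $\sum_{\nu\in S}n_\nu\log^+|c|_\nu=H$. The product formula for $\Delta_{ij}$ now yields
\begin{align*}
\sum_{\nu\notin S}e_{ij}(\nu)
&=\sum_{\nu\in S}n_\nu\log|\Delta_{ij}|_\nu-2\sum_{\nu\in Z'\setminus S}z_\nu\\
&\le(1+d)H-2\sum_{\nu\in Z'}z_\nu+O(E).
\end{align*}
Finally, $2\sum_{\nu\in Z'}z_\nu=\langle1+s_is_j\rangle H=(1+\langle s_is_j\rangle)H+o(H)$.
\end{proof}

\section{Four geodesics of equal length}\label{sec:four}

Let $I\subset\{1,\dots,k\}$ have four elements. Call $\nu\in Z$ \emph{balanced} for $I$ if exactly two of the signs $s_i(\nu)$, $i\in I$, are positive. Let $\chi_I$ be the indicator function of the balanced places.

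\begin{proposition}\label{prop:four}
Let $1\le\kappa<\frac43$, and suppose that $h(t)-\kappa\rad(t)$ is bounded above on $F\setminus\{0,1\}$. Then
\[
\langle\chi_I\rangle\le\frac{3\kappa-1}{4-3\kappa}\sum_{\substack{i,j\in I\\ i<j}}\bigl(|\alpha_i-\alpha_j|-\langle s_is_j\rangle\bigr)+o(1).
\]
\end{proposition}

\begin{proof}
Say $I=\{1,2,3,4\}$. The non-zero numbers
\[
T_1=\Delta_{12}\Delta_{34},\qquad T_2=\Delta_{13}\Delta_{42},\qquad T_3=\Delta_{14}\Delta_{23}
\]
have sum zero, by the Pl\"ucker relation. Put $t=-T_1/T_2$, so that $1-t=-T_3/T_2$. For every place $\nu$ put
\[
\delta_\nu=n_\nu\log\frac{\max_l|T_l|_\nu^3}{|T_1T_2T_3|_\nu}\ge0 .
\]
By the product formula,
\begin{equation}\label{eq:height}
\sum_\nu\delta_\nu=3\sum_\nu n_\nu\log\max(1,|t|_\nu,|1-t|_\nu)\le3h(t)+3\log2 .
\end{equation}
A finite place contributes to $\rad(t)$ exactly when the three numbers $|T_l|_\nu$ are not all equal. At such a place $\delta_\nu\ge\rho_\nu$.

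Suppose that $\nu$ is balanced. One of the $T_l$ is then a product of two determinants whose indices have equal signs. The other two are products of determinants whose indices have opposite signs. Lemma \ref{lem:local} gives $\delta_\nu\ge4z_\nu$ if $\nu\notin S$, and $\delta_\nu\ge4z_\nu-O(E)$ if $\nu\in S$.

Let $B$ be the set of places outside $S$ which contribute to $\rad(t)$ and are not balanced. Put $R=\sum_{\nu\in B}\rho_\nu$. We have shown that
\begin{equation}\label{eq:deltalower}
\sum_\nu\delta_\nu\ge4\langle\chi_I\rangle H+R-o(H).
\end{equation}
Since $\rho_\nu\le z_\nu$ for $\nu\in Z\setminus S$, we also have
\begin{equation}\label{eq:radupper}
\rad(t)\le\langle\chi_I\rangle H+R+O(1).
\end{equation}
Combining \eqref{eq:height}, \eqref{eq:deltalower} and \eqref{eq:radupper} with the hypothesis gives
\begin{equation}\label{eq:combine}
(4-3\kappa)\langle\chi_I\rangle H\le(3\kappa-1)R+o(H).
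\end{equation}

It remains to bound $R$. Let $\nu\notin S$ be a place which is not balanced and at which all six numbers $e_{ij}(\nu)$ vanish. There are three cases.
\begin{itemize}
\item If $\nu\notin Z$, every $T_l$ is a unit.
\item If $\nu\in Z$ and the four signs agree, every $|T_l|_\nu$ equals $|c|_\nu^4$.
\item If $\nu\in Z$ and exactly three signs agree, every $|T_l|_\nu$ equals $|c|_\nu^2$.
\end{itemize}
In each case $\nu\notin B$. So at every $\nu\in B$ some $e_{ij}(\nu)$ is at least $\rho_\nu$, and
\[
R\le\sum_{1\le i<j\le4}\ \sum_{\nu\notin S}e_{ij}(\nu).
\]
Lemma \ref{lem:excess} and \eqref{eq:combine} finish the proof.
\end{proof}

\section{Bounded multiplicity}\label{sec:bounded}

Proposition \ref{prop:four} says that few places are balanced unless the signs are negatively correlated or the $\alpha_i$ are far apart. Neither can happen for most quadruples in a large family. The first point is the following lemma.

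\begin{lemma}\label{lem:signs}
Consider $q\ge4$ signs $s_i=\pm1$. Let $P$ be the proportion of four-element sets of indices with exactly two positive signs. Let $G$ be the mean of $s_is_j$ over pairs of distinct indices. Then for every $\beta\ge12$,
\[
P+\beta G\ge\frac38-\frac{\beta}{q-1}.
\]
\end{lemma}

\begin{proof}
Suppose $r$ of the signs are positive, and put $y=r(q-r)\le q^2/4$. Then
\[
P=\frac{6y(y-q+1)}{q(q-1)(q-2)(q-3)},\qquad G=1-\frac{4y}{q(q-1)} .
\]
The derivative of $P+\beta G$ with respect to $y$ has the sign of
\[
6(2y-q+1)-4\beta(q-2)(q-3).
\]
For $y\le q^2/4$ this is at most $3q^2-48(q-2)(q-3)$, which is negative. So $P+\beta G$ is at least its value at $y=q^2/4$. There
\[
P=\frac38\cdot\frac{q(q-2)}{(q-1)(q-3)}\ge\frac38,\qquad G=-\frac1{q-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uncond}]
Suppose that $h(t)-\kappa\rad(t)$ is bounded above, and that infinitely many $L$ admit $k$ geodesics as in the statement. The length spectrum is discrete, so these $L$ tend to infinity and we are in the setting of Section \ref{sec:signs}. Number the geodesics so that $\alpha_1\le\dots\le\alpha_k$. Fix $q$ with $4\le q\le k$, and put
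\[
\beta=\frac{6(3\kappa-1)}{4-3\kappa}\ge12 .
\]

For $0\le l\le k-q$ let $J_l=\{l+1,\dots,l+q\}$, and let $d_l$ be the mean of $|\alpha_i-\alpha_j|$ over pairs of distinct indices in $J_l$. Then
\[
\binom q2 d_l=\sum_{r=1}^{q-1}r(q-r)(\alpha_{l+r+1}-\alpha_{l+r}).
\]
For fixed $r$, the sum of $\alpha_{l+r+1}-\alpha_{l+r}$ over $l$ telescopes and is at most $\frac12$. Also $\sum_r r(q-r)=q(q^2-1)/6$. Therefore $\sum_ld_l\le(q+1)/6$, and we can choose $l$ with
\[
d_l\le\frac{q+1}{6(k-q+1)} .
\]

For $\nu\in Z$, let $P(\nu)$ and $G(\nu)$ be the quantities of Lemma \ref{lem:signs} for the signs $s_i(\nu)$, $i\in J_l$. Averaging Proposition \ref{prop:four} over the four-element subsets of $J_l$ gives
\[
\langle P+\beta G\rangle\le\beta d_l+o(1).
\]
Apply Lemma \ref{lem:signs} at each place, recall that $\langle1\rangle\to1$, and let $L$ tend to infinity. We obtain
\begin{equation}\label{eq:final}
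\frac3{8\beta}\le\frac1{q-1}+\frac{q+1}{6(k-q+1)} .
\end{equation}

For given $\kappa$, this is false if we take first $q$ and then $k$ large enough. This defines $k(\kappa)$.

For $q=65$ and $k=769$, the right side of \eqref{eq:final} is $\frac1{64}+\frac{11}{705}<\frac1{32}$. The left side tends to $\frac1{32}$ as $\kappa\to1$. So $k(\kappa)=769$ works for $\kappa$ close to $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $x_0,y_0,z_0$ are algebraic, and let $F$ be the field they generate. By Theorem \ref{thm:uncond} and the $abc$ conjecture for $F$, for all but finitely many $L$ the simple closed geodesics of length $L$ form at most $768$ orbits under the isometry group. Hence $m_X(L)\le6\cdot768=4608$ for these $L$.

For general $X$, let $\mathcal I\subset\Q[x,y,z]$ be the ideal of polynomials vanishing at $(x_0,y_0,z_0)$. It is finitely generated, so its zeros in $(2,\infty)^3$ form a non-empty semialgebraic set defined over $\Q$. By the Tarski--Seidenberg principle, this set contains a point with algebraic coordinates. That point satisfies $x^2+y^2+z^2=xyz$, so it defines a once-punctured torus $X'$.

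Every equality $\phi(w)=\phi(w')$ on $X$ comes from a polynomial in $\mathcal I$, and therefore also holds on $X'$. By the algebraic case, only finitely many simple closed curves have multiplicity greater than $4608$ on $X'$. The same is then true on $X$. Each multiplicity is finite, so $m_X$ is bounded.

Finally, every hyperbolic four-punctured sphere $Y$ is a fourfold cover of an orbifold of signature $(2,2,2,\infty)$, and this orbifold is doubly covered by a once-punctured torus $X$. It is classical that these covers induce a bijection between the simple closed geodesics of $X$ and those of $Y$ which doubles lengths. So $m_Y(2L)=m_X(L)$.
\end{proof}

\section{Application to Markoff numbers}\label{sec:markoff}

\begin{proof}[Proof of Theorem \ref{thm:markoff}]
The modular torus $\M$ has $(x_0,y_0,z_0)=(3,3,3)$. Its simple closed geodesics have traces $3c$, where $c$ runs over the Markoff numbers. The isometry orbits of those with trace $3c$ correspond bijectively to the Markoff triples with largest entry $c$; see \cite{Co,Ai,MP}. Now apply Theorem \ref{thm:uncond} with $F=\Q$.
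\end{proof}

\begin{rem}\label{rem:szpiro}
A weaker hypothesis suffices for the boundedness of $\mu$. On $\M$ the archimedean place does not belong to $Z$, so \eqref{eq:deltalower} holds with the sum restricted to finite places. That sum equals $\log|ABC|$, where $A,B,C$ are coprime integers proportional to $T_1,T_2,T_3$.

It is therefore enough to assume that, for some $\theta=3\kappa<4$,
\[
|ABC|=O\Bigl(\prod_{p\mid ABC}p^{\theta}\Bigr)
\]
for all non-zero coprime integers with $A+B+C=0$. By means of the Frey curve, this follows from Szpiro's inequality between minimal discriminant and conductor with any exponent less than $8$. The conjectured exponent is $6+\varepsilon$.
\end{rem}

For Theorem \ref{thm:omega} we use an exact form of Lemma \ref{lem:excess}, together with the polynomial method for spherical codes \cite{DGS}.

\begin{proof}[Proof of Theorem \ref{thm:omega}]
Let $(a_i,b_i,c)$, $1\le i\le\mu(c)$, be the Markoff triples with largest entry $c$. Recall from \cite{Ai} that the entries of a triple are pairwise coprime, that $4\nmid c$, and that $3a_ib_i-c\le b_i$ when $c>1$. Let $c_0>1$ be the odd part of $c$. Then
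\[
a_i^2\le a_ib_i\le c/2\le c_0 ,
\]
so $\alpha_i:=\log a_i/\log c_0$ lies in $[0,\frac12]$.

Let $p^{e_p}$ exactly divide $c_0$. Then $b_i/a_i$ is a root of $T^2-3cT+1$ modulo $p^{2e_p}$. The discriminant $9c^2-4$ is prime to $p$, so there are exactly two roots. Label them $\pm1$, and let $s_i(p)$ be the label of $b_i/a_i$. Define unit vectors
\[
y_i=\Bigl(s_i(p)\sqrt{e_p\log p/\log c_0}\Bigr)_{p\mid c_0}\in\R^n ,
\]
and put $g_{ij}=y_i\cdot y_j$.

For $i\neq j$, the integer $a_ib_j-a_jb_i$ is non-zero by coprimality. It is divisible by the product of the $p^{2e_p}$ with $s_i(p)=s_j(p)$, and this product equals $c_0^{1+g_{ij}}$. On the other hand,
\[
|a_ib_j-a_jb_i|<\max(a_ib_j,a_jb_i)\le c_0^{1+|\alpha_i-\alpha_j|}.
\]
Hence $g_{ij}<|\alpha_i-\alpha_j|$.

Divide $[0,\frac12]$ into $n$ intervals of length $\delta=1/(2n)$. Suppose one of them contains $\alpha_i$ for $q\ge1$ indices $i$. In what follows, sums run over all ordered pairs of these indices. We have $-1\le g_{ij}\le\delta$ for $i\ne j$, so
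\[
\sum(g_{ij}-\delta)(g_{ij}+1)\le2(1-\delta)q<2q .
\]
The matrix $(g_{ij})$ is positive semidefinite, with trace $q$ and rank at most $n$. Thus $\sum g_{ij}\ge0$ and $\sum g_{ij}^2\ge q^2/n$, which gives
\[
\sum(g_{ij}-\delta)(g_{ij}+1)\ge\frac{q^2}n-\delta q^2=\frac{q^2}{2n}.
\]
So $q<4n$, and summing over the $n$ intervals gives $\mu(c)<4n^2$.
\end{proof}

\section{Concluding remarks, problems}

McShane and Parlier \cite{MP} suggested that Conjecture \ref{conj:markoff} is a problem in number theory rather than in hyperbolic geometry. Our proof agrees with this view. Geometry and the trace identities supply the conic and the sizes of the points on it. The contradiction comes from the prime factors of the trace.\\

\noindent{\bf Problems:}

\begin{enumerate}
\item Can the $abc$ conjecture be removed? We apply it only to twisted Fermat quartics with small coefficients. For the polynomials $z^d+c$ with $d\ge4$, where Looper's results \cite{Lo} were conditional, Zhang \cite{Zh} has recently announced an unconditional uniform boundedness theorem. We do not see how to do the same here.\\

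\item The finite set of exceptional lengths in Theorem \ref{thm:main} depends on $X$, through Proposition \ref{prop:growth} and through the constant in the $abc$ inequality for $F$. Does a form of $abc$ that is uniform in $F$ give one bound for all lengths on all once-punctured tori?\\

\item On a torus with geodesic boundary, the right side of \eqref{eq:conic} becomes $-c^2$ plus a non-zero constant. The fourth powers become squares, and our argument gives nothing. Does $abc$ still imply bounded multiplicity? What happens in higher genus?\\

\item Is $\mu(c)=O(n)$, in the notation of Theorem \ref{thm:omega}?
\end{enumerate}

\appendix
\section{Proof of Proposition \ref{prop:growth}}\label{app}

Changing the sign of a coordinate preserves \eqref{eq:fricke}, so we may assume that $w$ lies in the positive quadrant. There $\|\cdot\|$ is linear. Put $f=\log^+|\phi|$. Implied constants depend only on $X$ and on the absolute value.

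An \emph{edge} is an unordered basis $\{p,q\}$ of $\Z^2$ in the closed positive quadrant. Its \emph{children} are $\{p,p+q\}$ and $\{q,p+q\}$. Every edge is joined to the standard basis by a unique chain of edges, each a child of the one before. The chain ending at $\{u,v\}$ has fewer than $n$ terms.

Each entry of a triple is a root of $T^2-xyT+x^2+y^2$, where $x,y$ are the other two entries. Such a root satisfies $|T|\le2\max(1,|x|)\max(1,|y|)$. So for every basis $p,q$,
\begin{equation}\label{eq:tri}
f(p\pm q)\le f(p)+f(q)+\log2,\qquad |f(p)-f(q)|\le f(p\pm q)+\log2 .
\end{equation}
By induction along chains, for every edge $\{p,q\}$ and coprime $i,j\ge0$,
\begin{equation}\label{eq:sub}
f(ip+jq)\le if(p)+jf(q)+(i+j-1)\log2 .
\end{equation}
In particular $f(y)=O(\|y\|)$ for all primitive $y$ in the quadrant.

Call an edge $\{p,q\}$ \emph{escaping} if $|\phi(p)|\ge2$, $|\phi(q)|\ge2$ and $|\phi(p+q)|\ge|\phi(p-q)|$. The first part of the next lemma is a form of Bowditch's Fibonacci growth \cite{Bo}.

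\begin{lemma}\label{lem:escape}
Let $\{p,q\}$ be an edge.
\begin{enumerate}
\item If it is escaping, then so are its children, and for coprime $i,j\ge0$,
\[
|f(ip+jq)-if(p)-jf(q)|\le(i+j-1)\log2 .
\]
\item If it is not escaping, then $f(p)+f(q)\le f(p-q)+3\log2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the second identity in \eqref{eq:fricke},
\[
|\phi(p+q)|\ge\tfrac12|\phi(p)\phi(q)|\ge\max(|\phi(p)|,|\phi(q)|).
\]
It follows that
\[
|\phi(2p+q)|\ge|\phi(p)\phi(p+q)|-|\phi(q)|\ge|\phi(q)|.
\]
So $\{p,p+q\}$ is escaping, and by symmetry so is the other child. The first display gives $f(p+q)\ge f(p)+f(q)-\log2$. Induction gives the lower bound for $f(ip+jq)$, and \eqref{eq:sub} is the upper bound.

(2) If $|\phi(p)|<2$, then $f(p)\le\log2$, and $f(q)\le f(p-q)+2\log2$ by \eqref{eq:tri}. The case $|\phi(q)|<2$ is the same. Otherwise both are at least $2$ and $|\phi(p+q)|<|\phi(p-q)|$. Then $|\phi(p)\phi(q)|\le2|\phi(p-q)|$.
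\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}(1)]
Put $N=\sqrt n>1$, and assume $\|u\|\le\|v\|$.

Suppose first that $\|u\|<N$. Then $f(u)=O(N)$, and $f(v)\le f(w)+O(N)$ by \eqref{eq:tri}. Also
\[
\frac{\|v\|}nf(w)=f(w)-\frac{\|u\|}nf(w)=f(w)-O(N).
\]
This proves the claim for both $u$ and $v$.

Now suppose that $\|u\|\ge N$. Let $\{p,q\}$, with $\|p\|<\|q\|$, be the first edge in the chain to $\{u,v\}$ whose two members have norm at least $N$. The preceding edge is $\{p,q-p\}$, so $\|q-p\|<N$. Each of $u,v,w$ has the form $ip+jq$ with $i,j\ge0$ coprime and $i+j\le n/N=N$.

\emph{Case 1: $\{p,q\}$ is escaping.} Let $\Lambda$ be the linear form which agrees with $f$ at $p$ and $q$. By Lemma \ref{lem:escape}(1), $f$ and $\Lambda$ differ by $O(N)$ at $u$, $v$ and $w$.

Let $y\in\{u,v\}$. Both $\{y,w\}$ and $\{p,q\}$ are bases of $\Z^2$, and an alternating bilinear form has the same absolute value on all bases. Therefore
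\begin{align*}
\bigl|\Lambda(y)\|w\|-\Lambda(w)\|y\|\bigr|
&=\bigl|f(p)\|q\|-f(q)\|p\|\bigr|\\
&\le|f(p)-f(q)|\,\|q\|+f(q)\,\|q-p\| .
\end{align*}
By \eqref{eq:tri}, $|f(p)-f(q)|=O(N)$. Also $\|q\|\le n$ and $f(q)=O(n)$, so the right side is $O(Nn)$. Dividing by $n$ gives
\[
f(y)=\frac{\|y\|}nf(w)+O(N).
\]

\emph{Case 2: $\{p,q\}$ is not escaping.} By Lemma \ref{lem:escape}(1), no earlier edge of the chain is escaping. Every edge other than the standard basis has a strictly shorter member. Let $p_0,p_1,\dots,p_r=p$ be the successive distinct shorter members along the chain, up to the edge $\{p,q\}$. Here $p_0$ is a standard basis vector and $r\ge1$.

For $l\ge1$, the first edge in which $p_l$ is the shorter member is $\{p_l,p_l+p_{l-1}\}$. In particular $q=p_r+p_{r-1}$. Lemma \ref{lem:escape}(2) gives
\[
f(p_l)+f(p_l+p_{l-1})\le f(p_{l-1})+3\log2\qquad(1\le l\le r).
\]
Hence $f(p)+f(q)\le f(p_0)+3r\log2$.

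For $1\le l<r$ we have $p_{l+1}=p_{l-1}+ap_l$ for some integer $a\ge1$, so $\|p_{l+1}\|\ge2\|p_{l-1}\|$. Thus $r=O(\log n)$. By \eqref{eq:sub}, $f(y)=O(N\log n)$ for $y\in\{u,v\}$, and the claim follows because $f(w)\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}(2)]
For the $l$-th edge $\{p,q\}$ of the chain to $\{u,v\}$, starting from $l=0$, let $M_l>0$ be the largest of $|\phi(p)|$, $|\phi(q)|$ and $|\phi(p+q)|$. Consecutive triples differ by one move, so $M_l\le M_{l+1}+M_{l+1}^2$. If $M_{l+1}<M_l$, this gives
\[
\frac1{M_{l+1}}-\frac1{M_l}\le\frac{M_{l+1}}{M_l}<1 .
\]
If $M_{l+1}\ge M_l$, the left side is at most $0$. The chain has fewer than $n$ terms, so its last edge satisfies $1/M_l\le1/M_0+n$.
\end{proof}

\end{document}
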